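\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{ex}{Example}
\def\pf{\noindent{\bf Proof:} }
\def\qed{\hfill$\square$\medskip}
\def\Spec{\operatorname{Spec}}
\def\Proj{\operatorname{Proj}}
\def\Frac{\operatorname{Frac}}
\def\Hom{\operatorname{Hom}}
\def\Ker{\operatorname{Ker}}
\def\Sol{\operatorname{Sol}}
\def\BT{\textup{BT}}
\def\cO{\mathcal O}
\def\fS{\mathfrak S}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\fP{\mathfrak P}
\def\fQ{\mathfrak Q}

\begin{document}
\title{The classification of healthy regular semilocal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf ABSTRACT.} Let $p$ be a prime. Call a point of a regular scheme critical if its local ring has dimension $c\ge 2$ and $p\in(t_1^p,\ldots,t_c^p,(t_1\cdots t_c)^{p-1})$ for a regular system of parameters $t_1,\ldots,t_c$. Let $Y$ be the spectrum of a regular semilocal domain flat over $\mathbb Z_{(p)}$ and let $Z\subset Y$ be closed of codimension at least $2$. We prove that all Barsotti--Tate groups (equivalently, all abelian schemes) over $Y\setminus Z$ extend to $Y$ if and only if $Z$ has no critical point. This gives the optimal form of both parts of the purity theorem of Gabber--Vasiu, in every dimension and with no henselian hypothesis. The counterexamples come from a second theorem: an ideal $(a_1,\ldots,a_m)$ of a noetherian semilocal ring defines the zero scheme of a $p$-torsion section of an abelian scheme if and only if each $pa_i$ lies in $(a_1^p,\ldots,a_m^p)$.

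\section{Introduction}\label{S1}

We fix a prime $p$ and write $\BT$ for a Barsotti--Tate (i.e., $p$-divisible) group. Throughout, $R$ is a noetherian local ring with maximal ideal $\fm$, residue field $k$, spectrum $X$, and punctured spectrum $U$. For an ideal $I$ of any ring, $I^{[p]}$ is the ideal generated by the $p$-th powers of all elements of $I$.

We use the terminology of \cite{VZ}, Defs. 1 and 2. If $R$ has depth at least $2$, it is {\it $p$-quasi-healthy} (resp. {\it quasi-healthy}) when all $\BT$'s (resp. abelian schemes) over $U$ extend to $X$. A regular scheme $Y$ flat over $\mathbb Z_{(p)}$ is {\it $p$-healthy} (resp. {\it healthy}) when these objects extend across every closed subset of $Y_{\mathbb F_p}$ of codimension at least $2$ in $Y$. Such extensions are unique. The Raynaud--Gabber example (\cite{dJO}, Sect. 6) shows that they need not exist, and the problem of classifying the healthy and the $p$-healthy regular schemes is posed in \cite{V}, Sect. 1.

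Suppose that $R$ is regular of dimension $d$ and mixed characteristic $(0,p)$. Write $\widehat R=C(k)[[x_1,\ldots,x_d]]/(E)$, with $C(k)$ a Cohen ring, and let $h\in k[[x_1,\ldots,x_d]]$ be the reduction of $E$. Gabber and Vasiu (\cite{GV}, Thm. 1) consider the condition
$$h\notin (x_1^p,\ldots,x_d^p)+(x_1,\ldots,x_d)^{2p-2}.\leqno{(\natural)}$$
Under it they prove that (a) a $\BT$ over $\Frac(R)$ which extends in codimension $1$ extends to $X$, and (b) $R$ is $p$-quasi-healthy if $d\ge 2$. The case $d=2$ of (b) is due to Vasiu and Zink (\cite{VZ}, Thm. 3). In the opposite direction, \cite{VZ}, Thm. 28 and \cite{GV}, Sect. 1 give counterexamples when $p$ is divisible by suitable monomials. It is also reported in \cite{GV}, Sect. 1, with a reference to a companion work that we have not seen, that $(\natural)$ is necessary for (b) if $R$ is henselian and $d=2$. More recently, Guo (\cite{Gu}, Cor. F) showed, for regular schemes of finite type over a $p$-adic discrete valuation ring, that an individual $\BT$ extends exactly when an associated prismatic $F$-crystal is locally free.

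Our aim is to find necessary and sufficient conditions for both (a) and (b). We call a regular local ring {\it critical} if its dimension $c$ is at least $2$ and if, for a regular system of parameters $t_1,\ldots,t_c$, we have
$$p\in\big(t_1^p,\ldots,t_c^p,(t_1\cdots t_c)^{p-1}\big).$$
The choice of parameters is irrelevant (see Fact \ref{F2}). A point of a regular scheme is critical if its local ring is. The following theorem is our main result.

\begin{thm}\label{T1}
Let $B$ be a regular semilocal domain flat over $\mathbb Z_{(p)}$ and let $Y:=\Spec(B)$.

\medskip
{\bf (a)} The following four statements are equivalent:

\smallskip\noindent
{\bf (i)} every $\BT$ over $\Frac(B)$ which extends to all local rings of $Y$ of dimension $1$ extends to $Y$;

\noindent
{\bf (ii)} $Y$ is $p$-healthy;

\noindent
{\bf (iii)} $Y$ is healthy;

\noindent
{\bf (iv)} $Y$ has no critical point.

\medskip
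{\bf (b)} For a closed subset $Z\subset Y$ of codimension at least $2$, the following three statements are equivalent:

\smallskip\noindent
{\bf (i)} every $\BT$ over $Y\setminus Z$ extends to $Y$;

\noindent
{\bf (ii)} every abelian scheme over $Y\setminus Z$ extends to $Y$;

\noindent
{\bf (iii)} $Z$ contains no critical point of $Y$.
\end{thm}

\begin{cor}\label{C1}
Let $R$ be any regular local ring of dimension $d\ge 2$ and mixed characteristic $(0,p)$. Then $R$ is $p$-quasi-healthy if and only if it is quasi-healthy, if and only if it is not critical, if and only if
$$h\notin (x_1^p,\ldots,x_d^p)+(x_1,\ldots,x_d)^{d(p-1)}.$$
\end{cor}

As $(\natural)$ passes to localizations (\cite{GV}, Prop. 5), it excludes critical points. So Theorem \ref{T1} contains \cite{GV}, Thm. 1. Outside the range of $(\natural)$, properties (a) and (b) of that theorem are no longer equivalent (see Example \ref{E1}). For excellent $R$, Proposition \ref{P3} expresses (a) in terms of $h$ alone. For instance, if moreover $p=2$, $d\ge 2$ and $k$ is perfect, then $X$ is healthy if and only if $\widehat R/2\widehat R$ is strongly $F$-regular.

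The semilocal hypothesis cannot be removed from Theorem \ref{T1}, because being $p$-healthy is not inherited by open subschemes (see Example \ref{E2}). The correct global statement is as follows.

\begin{cor}\label{C2}
Let $Y$ be a regular integral noetherian scheme flat over $\mathbb Z_{(p)}$. Then $Y$ has no critical point if and only if all its open subschemes are $p$-healthy, if and only if all of them are healthy. In this case, a $\BT$ over the generic point which extends in codimension $1$ extends to $Y$.
\end{cor}

The main difficulty is to produce counterexamples over $B$ itself. Dieudonn\'e theory constructs group schemes only over completions of $B$, and a group scheme over a completion has no reason to descend. We use Jacobians instead. Call an ideal $I$ of a noetherian ring {\it $p$-stable} if $pI\subset I^{[p]}$. The next theorem needs no regularity or flatness assumption.

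\begin{thm}\label{T2}
Let $B$ be a noetherian semilocal ring and let $I$ be an ideal of $B$. Then $I$ is $p$-stable if and only if there exist an abelian scheme $\mathcal A$ over $B$ and a section $s\in\mathcal A(B)$ with $ps=0$ whose zero scheme is $\Spec(B/I)$. One can take $\mathcal A$ to be the Jacobian of a smooth projective curve over $B$.
\end{thm}

\begin{cor}\label{C3}
If $R$ has depth at least $2$ and has a $p$-stable $\fm$-primary ideal, then $R$ is neither $p$-quasi-healthy nor quasi-healthy.
\end{cor}

Section \ref{S2} explains how a vanishing torsion section obstructs purity. Section \ref{S3} shows that the prime ideal of a critical point is $p$-stable. Theorem \ref{T2} is proved in Section \ref{S4}. In Section \ref{S5} we prove that non-critical rings are $p$-quasi-healthy. The reduction to dimension $2$ used in \cite{GV} is not available there, as all two dimensional regular quotients of such a ring can be critical. Section \ref{S6} assembles the proofs of Theorem \ref{T1} and of the corollaries, and Section \ref{S7} contains complements. All finite group schemes are commutative.

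\section{Basic extension properties}\label{S2}

\begin{fact}\label{F1}
Let $j:W\to Y$ be an open embedding of noetherian schemes such that $\cO_{Y,y}$ has depth at least $2$ for all $y\notin W$.

\smallskip
{\bf (a)} Restriction to $W$ is fully faithful on finite flat schemes, on finite flat group schemes, and on $\BT$'s.

\smallskip
{\bf (b)} Suppose $Y$ is regular. A $\BT$ $D$ over $W$ extends to $Y$ if, for each $y\in Y$, its restriction to $W\times_Y\Spec(\cO_{Y,y})$ extends to $\Spec(\cO_{Y,y})$.
\end{fact}

\pf Part (a) follows from $j_*\cO_W=\cO_Y$. In (b), the sheaves $j_*\cO_{D[p^n]}$ are coherent and their formation commutes with localization. That they are locally free, and that the resulting group schemes form a $\BT$, can be checked over the local rings.\qed

The principle behind the next lemma goes back to the Raynaud--Gabber example; compare \cite{VZ}, Sect. 5 and \cite{GV}, footnote 1.

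\begin{lemma}\label{L1}
Suppose $R$ has depth at least $2$. Let $\mathcal A$ be a projective abelian scheme over $X$ and let $s\in\mathcal A(X)$ be a section with $ps=0$ which vanishes at the closed point and nowhere else. Then $s$ embeds $(\mathbb Z/p\mathbb Z)_U$ in $\mathcal A_U$, and the $\BT$ of the quotient abelian scheme $\mathcal A_U/\langle s\rangle$ does not extend to $X$.
\end{lemma}

\pf The sections $0,s,\ldots,(p-1)s$ are disjoint over $U$, whence the first assertion. Suppose that the $\BT$ of the quotient extends to $D$. By Fact \ref{F1} (a), the quotient map extends to $\alpha:\mathcal A[p^\infty]\to D$, we have $\alpha(s)=0$, and there exists $\beta:D\to\mathcal A[p^\infty]$ with $\alpha\beta=p$ and $\beta\alpha=p$.

The kernels of $\alpha$ and $\beta$ are finite over $X$. The orders of their fibers are upper semicontinuous functions whose product is the order of $\mathcal A[p]$. Hence both are constant, and the closed fiber of $\Ker(\alpha)$ has order $p$. So there is a linear surjection $R^p\to\cO(\Ker(\alpha))$. It is bijective over $U$, hence injective. Thus $\Ker(\alpha)$ is finite flat. The homomorphism $\mathbb Z/p\mathbb Z\to\Ker(\alpha)$ given by $s$ is an isomorphism over $U$, hence over $X$ by Fact \ref{F1} (a). This is impossible, as $s$ vanishes at the closed point.\qed

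\section{On $p$-stable ideals}\label{S3}

\begin{fact}\label{F2}
Let $I=(a_1,\ldots,a_m)$ be an ideal of a noetherian ring.

\smallskip
{\bf (a)} The ideal $I$ is $p$-stable if and only if $pI\subset(a_1^p,\ldots,a_m^p)$. In particular, $p$-stability is preserved by extension of ideals, and it can be checked at maximal ideals or after a faithfully flat extension.

\smallskip
{\bf (b)} A regular local ring of dimension at least $2$ is critical if and only if its maximal ideal is $p$-stable.
\end{fact}

\pf Let $I_0:=(a_1^p,\ldots,a_m^p)$. The multinomial formula gives $I_0\subset I^{[p]}\subset I_0+pI^2$. If $I$ is $p$-stable, then $M:=(pI+I_0)/I_0$ satisfies $M=IM$. As $I$ is nilpotent modulo $I_0$, we get $M=0$. This proves (a). For (b), recall that the socle of the quotient by $(t_1^p,\ldots,t_c^p)$ is generated by $(t_1\cdots t_c)^{p-1}$.\qed

\subsection{Passing to characteristic $p$}\label{SS31}

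In this subsection $R$ is complete and regular, of dimension $d$ and mixed characteristic $(0,p)$. Write $R=\fS/(E)$, where $\fS:=C(k)[[x_1,\ldots,x_d]]$ and the $x_i$'s map to a regular system of parameters. The constant term of $E$ is $p$ times a unit. Let $A:=\fS/p\fS$, let $\fn$ be its maximal ideal, and let $h\in\fn\setminus\{0\}$ be the image of $E$. As $R/pR=A/hA$, ideals of $R$ containing $p$ correspond to ideals of $A$ containing $h$, and corresponding primes have the same height.

Let $\sigma$ be a Frobenius lift of $\fS$ which preserves $C(k)$ and maps $x_i$ to $x_i^p$. It is a local endomorphism of a regular ring with artinian closed fiber, so it is faithfully flat. Looking at constant terms we get
$$\sigma(E)=E^p+p\epsilon\quad\text{with}\quad\epsilon\in\fS^\times.$$
We also write $\sigma$ for the Frobenius endomorphism of $A$, which is flat as well.

We call an ideal $J$ of $A$ {\it compatible} if $hJ\subset J^{[p]}$. This notion, and part (c) below, are standard in the theory of $F$-singularities (see \cite{S}).

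\begin{lemma}\label{L2}
Let $I\subset R$ and $J\subset A$ be corresponding ideals, with $p\in I$ and $h\in J$.

\smallskip
{\bf (a)} If $J$ is compatible, then $I$ is $p$-stable.

\smallskip
{\bf (b)} Suppose that for each associated prime $\fq$ of $R/I$ we can write $IR_{\fq}=(t_1,\ldots,t_c)$ with $c\ge 2$ and $p\in(t_1^p,\ldots,t_c^p,(t_1\cdots t_c)^{p-1})R_{\fq}$. Then $J$ is compatible.

\smallskip
{\bf (c)} If $J'$ is any compatible ideal of $A$, then the associated primes of $A/J'$ are compatible.
\end{lemma}

\pf For (a), view $R_1:=\fS/(\sigma(E))$ as a faithfully flat $R$-algebra via $\sigma$. Let $g_0=E,g_1,\ldots,g_m\in\fS$ lift generators of $J$. We use the same letters for their classes modulo $\sigma(E)$. In $R_1$ we have $p=-\epsilon^{-1}E^p$, and therefore
$$IR_1=(p,\sigma(g_1),\ldots,\sigma(g_m))=(g_0^p,\ldots,g_m^p).$$
Compatibility means that $Eg_i\in(p,g_0^p,\ldots,g_m^p)\fS$ for all $i$. So the class of $Eg_i$ lies in $IR_1$, and $pg_i^p=-\epsilon^{-1}(Eg_i)^p\in(IR_1)^{[p]}$. Thus $IR_1$ is $p$-stable, and so is $I$.

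For (b), let $(\mathfrak T,\mathfrak t)$ be the localization of $\fS$ at the inverse image of $\fq$, and let $\fQ\subset A$ correspond to $\fq$. Lift the $t_i$'s to $\mathfrak t$. We can write $p=F+Ew$ with $w\in\mathfrak T$ and $F\in(t_1^p,\ldots,t_c^p,(t_1\cdots t_c)^{p-1})\subset\mathfrak t^2$. As $\mathfrak T/p\mathfrak T=A_{\fQ}$ is regular, $p\notin\mathfrak t^2$. So $w$ is a unit, and
$$h\in(t_1^p,\ldots,t_c^p,(t_1\cdots t_c)^{p-1})A_{\fQ}.$$
It follows that $J_{\fQ}=(t_1,\ldots,t_c)A_{\fQ}$ and $hJ_{\fQ}\subset J_{\fQ}^{[p]}$. This holds for each associated prime $\fQ$ of $A/J$. By prime avoidance, there is a non-zero-divisor $b$ on $A/J$ with $bhJ\subset J^{[p]}$. As $\sigma$ is flat, $b^p$ is a non-zero-divisor on $A/J^{[p]}$. Hence $hJ\subset J^{[p]}$.

For (c), an associated prime has the form $(J':b)$. By the flatness of $\sigma$ we have $h(J':b)\subset(J'^{[p]}:b^p)=(J':b)^{[p]}$.\qed

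Taking $I=\fm$ in (a) and (b), we get for $d\ge 2$:
\begin{equation}\label{EQ1}
R\text{ is critical}\iff h\fn\subset\fn^{[p]}\iff h\in\fn^{[p]}+\fn^{d(p-1)}.
\end{equation}
The use of annihilators in the next lemma is taken from \cite{VZ}, Sect. 3, where $d=2$.

\begin{lemma}\label{L3}
Suppose that $d\ge 2$ and that $R$ is not critical. Let $M$ be an $A$-module of finite length such that multiplication by $h$ on $\sigma^*M$ factors $A$-linearly through $M$. Then $M=0$.
\end{lemma}

\pf Let $J$ be the annihilator of $M$. By flatness, $J^{[p]}$ is the annihilator of $\sigma^*M$. So $J$ is compatible. If $M\neq 0$, then $\fn$ is compatible by Lemma \ref{L2} (c), contrary to (\ref{EQ1}).\qed

\subsection{A specialization property}

\begin{prop}\label{P1}
Let $B$ be a regular noetherian domain flat over $\mathbb Z_{(p)}$ and let $\fp$ be a prime ideal such that $B_{\fp}$ is critical. Then $\fp$ is a $p$-stable ideal of $B$.
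\end{prop}

\pf By Fact \ref{F2} (a), it suffices to show that $I:=\fp R$ is $p$-stable when $R$ is the completion of $B$ at a maximal ideal containing $\fp$. As $R/I$ is flat over the domain $B/\fp$, each associated prime $\fq$ of $R/I$ lies over $\fp$. So $R_{\fq}$ is a $B_{\fp}$-algebra, and a regular system of parameters of $B_{\fp}$ satisfies the hypothesis of Lemma \ref{L2} (b). We conclude by Lemma \ref{L2} (b) and (a).\qed

\section{Proof of Theorem \ref{T2}}\label{S4}

Suppose first that $\mathcal A$ and $s$ exist. We use the classical formal group argument. By Fact \ref{F2} (a) we can assume that $B$ is complete local and $I\neq B$. Then $s$ is a point of the formal group of $\mathcal A$, and its coordinates $a_1,\ldots,a_g$ generate $I$. Modulo $p$, multiplication by $p$ factors through the Frobenius morphism. So its $i$-th coordinate lies in
$$pX_i+p(X_1,\ldots,X_g)^2+(X_1^p,\ldots,X_g^p).$$
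Thus $ps=0$ gives $pI\subset pI^2+(a_1^p,\ldots,a_g^p)$. As in the proof of Fact \ref{F2} (a), it follows that $I$ is $p$-stable.

From now on we assume that $I$ is $p$-stable. We will construct a smooth curve on which two equations $uv=z^p$ and $u'v'=z'^p$ hold, the second being congruent to the first modulo $I$. The section $s$ will be the difference of the divisors $u'=z'=0$ and $u=z=0$.

\subsection{The equations}

Let $\mathfrak r$ be the Jacobson radical of $B$. Choose $a_1\in I$ congruent to $1$ modulo each maximal ideal not containing $I$, and let $a_2,\ldots,a_m$ generate $I\cap\mathfrak r$. As $(1-a_1)I\subset I\cap\mathfrak r$, we have $I=(a_1,\ldots,a_m)$.

Let $P$ be the polynomial $B$-algebra in the $3m+3$ variables $u_j,v_j,z_j$, $0\le j\le m$, graded by $\deg u_j=\deg z_j=1$ and $\deg v_j=p-1$. Put $u:=u_0$, $v:=v_0$, $z:=z_0$ and
$$u':=u+\sum_{j=1}^m a_j^pu_j,\qquad v':=v+\sum_{j=1}^m a_j^pv_j,\qquad z':=z+\sum_{j=1}^m a_jz_j.$$
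Consider a mixed term in the multinomial expansion of $z'^p$. If it involves $z$, then its coefficient lies in $pI$. If not, it involves some $z_i$ and $z_j$ with $1\le i<j$, and its coefficient lies in $pI\mathfrak r$. As $pI\subset(a_1^p,\ldots,a_m^p)$, there exist forms $f_1,\ldots,f_m\in B[z_0,\ldots,z_m]$ of degree $p$ such that
\begin{equation}\label{EQ2}
z'^p=z^p+\sum_{j=1}^m a_j^pf_j\qquad\text{and}\qquad f_j\equiv z_j^p\pmod{(z,\mathfrak r)}.
\end{equation}
This is the only place where $p$-stability is used. Put $f_0:=z^p$ and
$$r_0:=uv-f_0,\qquad r_j:=u_jv+u'v_j-f_j\quad(1\le j\le m).$$
These elements are homogeneous of degree $p$, and (\ref{EQ2}) gives
\begin{equation}\label{EQ3}
r_0+\sum_{j=1}^m a_j^pr_j=uv+(u'-u)v+u'(v'-v)-z'^p=u'v'-z'^p.
\end{equation}
Let $Q:=P/(r_0,\ldots,r_m)$ and $T:=\Proj(Q)$, and consider the closed subset
$$\Sigma:=V(u,v)\cup V(u',v')\cup V(u',v)\cup V(u_0,\ldots,u_m)$$
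of $T$. The complement of $\Sigma$ is covered by the loci $u_j\neq 0$. So over it $\cO(1)$ is invertible, $\cO(n)=\cO(1)^{\otimes n}$, and the punctured affine cone is a $\mathbb G_m$-torsor.

\begin{lemma}\label{L4}
Let $\kappa$ be the residue field of a maximal ideal of $B$. Then $\dim\Sigma_\kappa\le 2m-1$, and $T_\kappa\setminus\Sigma_\kappa$ is smooth over $\kappa$ of pure dimension $2m+1$.
\end{lemma}

\pf By (\ref{EQ2}), the forms $f_0,\ldots,f_m$ have no non-trivial common zero over $\bar\kappa$. So $\kappa[z_0,\ldots,z_m]$ is finite over $\kappa[f_0,\ldots,f_m]$, and therefore $Q_\kappa$ is finite over the polynomial ring in the $2m+2$ variables $u_j,v_j$. Each of the four pieces of $\Sigma_\kappa$ is defined by at least two independent linear forms in these variables. This gives the bound on $\dim\Sigma_\kappa$.

It remains to check that outside $\Sigma_\kappa$ the Jacobian matrix of $r_0,\ldots,r_m$ with respect to the pairs of variables $(u_0,v_0),\ldots,(u_m,v_m)$ has rank $m+1$. In $\kappa$ we have $a_2=\cdots=a_m=0$. If also $a_1=0$, then $u'=u$, and the matrix is block triangular with all diagonal $1\times 2$ blocks equal to $(v,u)$. If $a_1\neq 0$, we replace the variables $(u_1,v_1)$ by $(u',v')$ and, using (\ref{EQ3}), the equation $r_1$ by $u'v'-z'^p$. The matrix is again block triangular, with diagonal blocks $(v,u)$, $(v',u')$, and $(v,u')$ repeated $m-1$ times. None of these blocks vanishes outside $\Sigma_\kappa$.\qed

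\subsection{The curve}

We embed $T$ in a projective space over $B$ by means of $Q_n$, for a sufficiently divisible $n\ge 3$. We choose successively homogeneous elements $g_1,\ldots,g_{2m}\in P$, of positive degrees divisible by $n$, such that for all $i$ and all $\kappa$ as above:

\medskip\noindent
{\bf (i)} $V(g_1,\ldots,g_i)\cap(T_\kappa\setminus\Sigma_\kappa)$ is smooth of pure dimension $2m+1-i$;

\smallskip\noindent
{\bf (ii)} $V(g_1,\ldots,g_i)\cap\Sigma_\kappa$ has dimension at most $2m-1-i$.

\medskip\noindent
For (ii) it is enough that $g_i$ does not vanish at one chosen closed point of each irreducible component of $V(g_1,\ldots,g_{i-1})\cap\Sigma_\kappa$. Over a given $\kappa$, a suitable $g_i$ exists in each large degree divisible by $n$: this is Bertini's theorem if $\kappa$ is infinite, and \cite{P}, Thm. 1.2 if $\kappa$ is finite. There are only finitely many $\kappa$'s, so we can fix a common degree and lift to $B$ by the Chinese remainder theorem.

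Let $\Lambda:=Q/(g_1,\ldots,g_{2m})$ and $C:=\Proj(\Lambda)$. The closed fibers of $C$ are smooth curves disjoint from $\Sigma$. As $C$ is proper over $B$, it is disjoint from $\Sigma$ and all its fibers have dimension at most $1$. So $\Lambda$ is defined by $3m+1$ equations in $3m+3$ variables and has fibers of dimension $2$. In other words, it is a relative global complete intersection. Hence it is flat over $B$ with Cohen--Macaulay fibers (\cite{SP}, Tag 00SW). It follows that $C$ is flat over $B$, and thus smooth of relative dimension $1$.

Let $B'$ be a noetherian $B$-algebra. Being flat with Cohen--Macaulay fibers of dimension $2$, the algebra $\Lambda\otimes_BB'$ has depth at least $2$ along its irrelevant ideal. Therefore
\begin{equation}\label{EQ4}
H^0(C_{B'},\cO(i))=\Lambda_i\otimes_BB'\qquad(i\ge 0).
\end{equation}
The case $i=0$ shows that the fibers of $C$ are geometrically connected. So $\mathcal A:=\operatorname{Pic}^0_{C/B}$ is a projective abelian scheme (\cite{BLR}, Sect. 9.4, Prop. 4). Note also that $\Lambda_1=P_1$, since all our equations have degree at least $2$.

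\subsection{The torsion section}

Let $\Delta$ and $\Delta'$ be the closed subschemes of $C$ defined by $(u,z)$ and by $(u',z')$. At a point of $C$ where $u$ vanishes, $z$ vanishes too, and $v$ is invertible because $C\cap\Sigma=\emptyset$. Near such a point $u=z^p/v$, and $\Delta$ is defined by $z$ alone. By (\ref{EQ4}), $z$ is non-zero on each geometric fiber of $C$, and these fibers are integral. So $\Delta$ is a relative effective Cartier divisor with $p\Delta=\operatorname{div}(u)$. By (\ref{EQ3}), the same argument applies to $\Delta'$ and gives $p\Delta'=\operatorname{div}(u')$.

Both $u$ and $u'$ are sections of $\cO(1)$. Hence the $p$-th power of $\cO_C(\Delta'-\Delta)$ is trivial, and this line bundle defines a section $s\in\mathcal A(B)$ with $ps=0$. Let $I'$ be the ideal of the zero scheme of $s$. Modulo $I$ we have $\Delta=\Delta'$, so $I'\subset I$.

It remains to show that the $a_i$'s vanish in $B':=B/I'$. The algebra $\Lambda/(u,z)$ is the quotient of $P$ by the $3m+2$ elements $u,z,r_1,\ldots,r_m,g_1,\ldots,g_{2m}$, and its $\Proj$ is finite over $B$. So it is a relative global complete intersection of relative dimension $1$. Its base change to $B'$ thus has positive depth along the irrelevant ideal, so its degree $1$ part injects into $H^0(\Delta_{B'},\cO(1))$. By (\ref{EQ3}), the same holds for $\Lambda/(u',z')$ and $\Delta'$. With (\ref{EQ4}), we get
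$$H^0(C_{B'},\cO(1)(-\Delta))=B'u\oplus B'z,\qquad H^0(C_{B'},\cO(1)(-\Delta'))=B'u'\oplus B'z'.$$

As $s$ vanishes over $B'$ and $\operatorname{Pic}(B')=0$, there is an isomorphism $\theta:\cO(-\Delta')\to\cO(-\Delta)$ over $C_{B'}$. Write
$$\theta(u')=\alpha u+\beta z,\qquad\theta(z')=\gamma u+\delta z,$$
where $\alpha,\beta,\gamma,\delta\in B'$ and $\alpha\delta-\beta\gamma$ is a unit. As $z'\theta(u')=\theta(z'u')=u'\theta(z')$, the polynomial
$$q:=z'(\alpha u+\beta z)-u'(\gamma u+\delta z)$$
vanishes in $\Lambda_2\otimes_BB'$ by (\ref{EQ4}). The $g_i$'s have degree at least $3$, so $q$ is a $B'$-linear combination of $r_0,\ldots,r_m$. The monomial $u_jv_0$ has coefficient $1$ in $r_j$, and it occurs neither in the other $r_i$'s nor in $q$. Hence $q=0$ in $P\otimes_BB'$.

The coefficient of $z_0^2$ in $q$ is $\beta$. So $\beta=0$, and $\alpha$ is a unit. For $i\ge 1$, the coefficient of $u_0z_i$ in $q$ is $\alpha a_i$. So $a_i=0$ in $B'$. Thus $I'=I$, and Theorem \ref{T2} is proved.\qed

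\section{Purity over non-critical rings}\label{S5}

This section is devoted to the following statement.

\begin{prop}\label{P2}
Let $R$ be regular of dimension $d\ge 2$ and mixed characteristic $(0,p)$. If $R$ is not critical, then it is $p$-quasi-healthy.
\end{prop}

There is a flat local extension $R\to R'$ such that $R'$ is complete with maximal ideal $\fm R'$ and algebraically closed residue field. It is not critical by Fact \ref{F2}, and $p$-quasi-healthiness descends from $R'$ to $R$ by \cite{GV}, Lem. 3. So we assume that $R$ is complete and $k$ is algebraically closed, and we use the notation of Subsection \ref{SS31}. If $d=2$, then $(\natural)$ holds by (\ref{EQ1}) and the proposition is \cite{VZ}, Thm. 3.

Let now $d\ge 3$, let $D$ be a $\BT$ over $U$, and put $H:=D[p]$. We will attach to $H$ a vector bundle over the punctured spectrum of $A$, by gluing an \'etale Frobenius module to Dieudonn\'e modules (for a related gluing see \cite{Gu}, Thm. E). Lemma \ref{L3} will show that this bundle is trivial.

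\subsection{Review of Dieudonn\'e modules}

We write $\sigma$ for the Frobenius lift of any prism (\cite{BS}). We need two results of Ansch\"utz and Le Bras.

\medskip\noindent
{\bf (D1)} (\cite{ALB}, Sect. 4.) A $\BT$ $G$ over a quasi-syntomic ring (e.g., a $p$-complete regular ring or a perfectoid ring) has a prismatic Dieudonn\'e crystal, compatible with base change. Its value on a prism is a finite projective module $M$ with a linear map $\varphi:\sigma^*M\to M$ whose cokernel is killed by the ideal of the prism. For $G=\mathbb Q_p/\mathbb Z_p$ one gets the structure sheaf with its Frobenius.

\smallskip\noindent
{\bf (D2)} (\cite{ALB}, Subsect. 5.1; due to Lau for $p>2$.) Let $S=W(S^\flat)/(\xi)$ be a perfectoid ring. Finite locally free group schemes $K$ of $p$-power order over $S$ are antiequivalent, compatibly with base change, to finitely presented $W(S^\flat)$-modules $M=M(K)$ of projective dimension at most $1$, killed by a power of $p$, and equipped with linear maps $\varphi:\sigma^*M\to M$ and $\psi:M\to\sigma^*M$ whose two composites are $\xi$. Moreover, $M(G[p])$ is the reduction modulo $p$ of the module of (D1).

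\medskip
Let $M$ be a finite projective module over an $\mathbb F_p$-algebra, with a linear map $\varphi:\sigma^*M\to M$. Let $\Sol(M)$ be the finite flat group scheme of linear forms $\lambda$ on $M$ such that $\lambda(\varphi(1\otimes x))=\lambda(x)^p$ for all $x\in M$. It is \'etale if $\varphi$ is bijective. Over a regular $\mathbb F_p$-algebra, $\Sol$ is an antiequivalence from the modules with bijective $\varphi$ to the finite \'etale group schemes killed by $p$ (\cite{K}, Prop. 4.1.1).

If $S$ is a $p$-torsion free perfectoid ring, then each finite \'etale $S[\frac1p]$-algebra $L$ is a perfectoid Tate ring, and $L\mapsto L^\flat$ is an equivalence onto the finite \'etale $S^\flat[\frac1\xi]$-algebras (\cite{KL}, Thm. 3.6.21). Moreover, the subring $L^\circ$ of power bounded elements is a perfectoid ring with tilt $L^{\flat\circ}$ (\cite{BMS}, Lems. 3.20 and 3.21).

\begin{lemma}\label{L5}
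In (D2), suppose that $S$ is $p$-torsion free and that $M=M(K)$ is a finite projective $S^\flat$-module. Then the tilt of $K_{S[1/p]}$ is isomorphic to $\Sol(M[\frac1\xi])$, naturally in $K$ and $S$.
\end{lemma}

\pf For $L$ as above we have natural identifications
$$K(L)=K(L^\circ)=\Hom(\mathbb Z/p\mathbb Z,K_{L^\circ})=\Sol(M)(L^{\flat\circ})=\Sol(M)(L^\flat).$$
The first and the last hold because $K$ and $\Sol(M)$ are finite and the subrings of power bounded elements are integrally closed. The second holds because $p$ kills $K$. The third is (D2) over $L^\circ$. Here a map to $M(\mathbb Z/p\mathbb Z)$ which commutes with $\varphi$ also commutes with $\psi$, as $\varphi$ is bijective on the target. We conclude by Yoneda's lemma.\qed

\subsection{A vector bundle attached to $H$}

Let $f$ run through the square-free monomials in $x_1,\ldots,x_d$, including $f=1$. Let $\fS_f$ be the $(p,E)$-adic completion of $\fS[\frac1f]$. Then $\sigma$ extends to $\fS_f$, and $(\fS_f,(E))$ is a prism. The ring $R_f:=\fS_f/(E)$ is the $p$-adic completion of $R[\frac1f]$, and $A_f:=\fS_f/(p)$ is the $h$-adic completion of $A[\frac1f]$. Both are regular (possibly zero).

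Let $\fS_f^\infty$ be the completed colimit of $\fS_f$ along $\sigma$. It is a perfect prism. So $R_f^\infty:=\fS_f^\infty/(E)$ is perfectoid, and its tilt $A_f^\infty:=\fS_f^\infty/(p)$ is the $h$-adic completion of the perfection of $A_f$ (\cite{BS}, Sect. 3). We omit the index $f=1$.

The ring $R^\infty$ is the $p$-adic completion of the faithfully flat $R$-algebra $\varinjlim_n\fS/(\sigma^n(E))$. As $R$ is noetherian, $R^\infty$ is faithfully flat over $R$. The ring $R_f^\infty$ is the $p$-adic completion of $R^\infty[\frac1f]$, so it is $p$-torsion free. Likewise, $A_f^\infty$ is $h$-torsion free.

The perfection of $A_f$ is henselian along $(h)$. By \cite{GR}, Prop. 5.4.53 and the topological invariance of the \'etale site, $A_f[\frac1h]$ and $A_f^\infty[\frac1h]$ have the same finite \'etale covers. Composing with tilting, we get equivalences $\tau_f$ from finite \'etale schemes over $R_f^\infty[\frac1p]$ to finite \'etale schemes over $A_f[\frac1h]$. They commute with base change from $f$ to a multiple of $f$.

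Let $(N_{\textup{\'et}},\varphi)$ be the module over $A[\frac1h]$ such that $\Sol(N_{\textup{\'et}})=\tau_1(H_{R^\infty[1/p]})$. For $f\neq 1$, the scheme $\Spec(R_f)$ maps to $U$. Let $(N_f,\varphi)$ be the reduction modulo $p$ of the value on $\fS_f$ of the crystal of $D_{R_f}$. It is a finite projective $A_f$-module, and $N_f\otimes_{A_f}A_f^\infty=M(H_{R_f^\infty})$. Lemma \ref{L5} identifies $\tau_f(H_{R_f^\infty[1/p]})$ with $\Sol(N_f[\frac1h])$. This identification comes from a unique $\varphi$-equivariant isomorphism
$$\iota_f:N_{\textup{\'et}}\otimes_AA_f\longrightarrow N_f[\tfrac1h].$$
By \cite{BL}, the triple $(N_{\textup{\'et}}[\frac1f],N_f,\iota_f)$ defines a finite projective $A[\frac1f]$-module. These triples are compatible with base change from $f$ to its multiples. So the modules glue to a vector bundle $\mathcal N$ over the punctured spectrum $\mathcal U$ of $A$, equipped with a map $\varphi:\sigma^*\mathcal N\to\mathcal N$.

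The map $\varphi$ is bijective after inverting $h$, and its cokernel is killed by $h$, since this is so over each $A_f$ with $f\neq 1$. Hence $\psi:=h\varphi^{-1}$ is a map $\mathcal N\to\sigma^*\mathcal N$, and both composites of $\varphi$ and $\psi$ are $h$.

\begin{lemma}\label{L6}
The $A$-module $N:=H^0(\mathcal U,\mathcal N)$ is free of finite rank.
\end{lemma}

\pf The module $N$ is finitely generated and reflexive, so it has depth at least $2$. Let $1\le i\le d-2$ and put $M:=H^i(\mathcal U,\mathcal N)=H^{i+1}_{\fn}(N)$. By local duality, $M$ is dual to $\operatorname{Ext}_A^{d-i-1}(N,A)$, which is supported at $\fn$. So $M$ has finite length. By flat base change, $H^i(\mathcal U,\sigma^*\mathcal N)=\sigma^*M$. Thus $\varphi$ and $\psi$ factor multiplication by $h$ on $\sigma^*M$ through $M$, and $M=0$ by Lemma \ref{L3}. Therefore $N$ has depth $d$ and is free.\qed

\subsection{Extending $H$}

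By Lemma \ref{L6} and (D2), there is a finite locally free group scheme $H'$ over $R^\infty$ with $M(H')=(N\otimes_AA^\infty,\varphi,\psi)$.

For $f\neq 1$ we have $N\otimes_AA_f^\infty=M(H_{R_f^\infty})$. This identification respects $\varphi$, and hence $\psi$, as there is no $h$-torsion. So it gives an isomorphism $\alpha_f:H'\to H$ over $R_f^\infty$. On the other hand, the equality $N[\frac1h]=N_{\textup{\'et}}$ and Lemma \ref{L5} give an isomorphism $\alpha:H'\to H$ over $R^\infty[\frac1p]$. By the naturality in Lemma \ref{L5} and the definition of $\iota_f$, the isomorphisms $\alpha$ and $\alpha_f$ agree over $R_f^\infty[\frac1p]$.

A $p$-torsion free ring $S$ with $p$-adic completion $\widehat S$ is the fiber product of $S[\frac1p]$ and $\widehat S$ over $\widehat S[\frac1p]$. Applying this to $S=R^\infty[\frac1{x_i}]$, we see that $\alpha$ and $\alpha^{-1}$ extend uniquely over each $R^\infty[\frac1{x_i}]$. So $H'$ and $H$ become isomorphic over $U^\infty:=U\times_X\Spec(R^\infty)$. Flat base change gives $H^0(U^\infty,\cO)=R^\infty$ and
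$$H^0(U,\cO_H)\otimes_RR^\infty=H^0(U^\infty,\cO_{H'})=\cO(H').$$
By faithfully flat descent, $H^0(U,\cO_H)$ is a free $R$-module of finite rank. By Fact \ref{F1} (a), $H$ extends to a finite flat group scheme $H_1$ over $X$.

\subsection{End of the proof of Proposition \ref{P2}}

We use the purity theorem of \v{C}esnavi\v{c}ius and Scholze (\cite{CS}, Thm. 1.1.1). It says that for a finite flat group scheme over a complete intersection local ring of dimension $d$, the flat cohomology with support in the closed point vanishes in degrees less than $d$. For $d\ge 3$, torsors therefore extend across the closed point.

Suppose that $D[p^n]$ extends to a finite flat group scheme $H_n$ over $X$. The morphism $p^n:D[p^{n+1}]\to D[p]$ is an $H_n$-torsor over $H_1\times_XU$. A finite flat group scheme is syntomic over its base, so $H_1$ is a disjoint union of spectra of complete intersection local rings of dimension $d$. Hence the torsor extends to an $H_n$-torsor $H_{n+1}\to H_1$.

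By Fact \ref{F1} (a), $H_{n+1}$ is a finite flat group scheme extending $D[p^{n+1}]$, and the action of $H_n$ is by translations through a homomorphism $H_n\to H_{n+1}$. So we have an exact sequence
$$0\to H_n\to H_{n+1}\to H_1\to 0.$$
The composite of $H_{n+1}\to H_1$ with the closed embedding $H_1\to\cdots\to H_{n+1}$ is $p^n$, as this is so over $U$. Thus $H_n=H_{n+1}[p^n]$. The order of $H_n$ is the $n$-th power of that of $H_1$. So the $H_n$'s form a $\BT$ over $X$ which extends $D$.\qed

\section{Proofs of Theorem \ref{T1} and of the corollaries}\label{S6}

\subsection{Proof of Theorem \ref{T1} (b)}\label{SS61}

Suppose that $Z$ contains a critical point $\fp$. By Proposition \ref{P1} and Theorem \ref{T2}, there exist a Jacobian $\mathcal A$ over $Y$ and a $p$-torsion section $s$ with zero scheme $\Spec(B/\fp)$. Let $\mathcal A'$ be the quotient of $\mathcal A$ by $\langle s\rangle$ over $Y\setminus V(\fp)\supset Y\setminus Z$. If the restriction of $\mathcal A'[p^\infty]$ to $Y\setminus Z$ had an extension to $Y$, then by Fact \ref{F1} (a) this would be an extension of $\mathcal A'[p^\infty]$. This contradicts Lemma \ref{L1} over $B_{\fp}$. So both (i) and (ii) fail.

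Suppose now that $Z$ has no critical point. The following arguments apply to every regular integral noetherian $Y$ flat over $\mathbb Z_{(p)}$. For each $y\in Z$, the ring $\cO_{Y,y}$ is both $p$-quasi-healthy and quasi-healthy. In residue characteristic $0$, this follows from the purity of the branch locus (\cite{G2}, Exp. X, Thm. 3.4) and from \cite{G1}, Cor. 4.5. In residue characteristic $p$, it follows from Proposition \ref{P2} and from \cite{VZ}, Prop. 23 (b), by which a $p$-quasi-healthy regular local ring of mixed characteristic $(0,p)$ is quasi-healthy.

Let $D$ be a $\BT$ over $Y\setminus Z$. We check by induction on $\dim\cO_{Y,y}$ that $D$ extends over $\cO_{Y,y}$ for each $y\in Z$. By the inductive hypothesis and Fact \ref{F1} (b), it extends over the punctured spectrum, and hence over $\cO_{Y,y}$. A second application of Fact \ref{F1} (b) gives (i).

Given an abelian scheme over $Y\setminus Z$, extend it over an open subscheme $W$ which is maximal for this property. Suppose that $Y\setminus W$ is non-empty, and let $y$ be one of its generic points. Then $W\times_Y\Spec(\cO_{Y,y})$ is the punctured spectrum, so the abelian scheme extends over $\cO_{Y,y}$. By a limit argument it extends over the union of $W$ and a neighborhood of $y$. This contradiction gives (ii).\qed

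\subsection{Proof of Theorem \ref{T1} (a)}\label{SS62}

The closure of a critical point lies in $Y_{\mathbb F_p}$ and has codimension at least $2$ in $Y$. So part (b) shows that (ii), (iii) and (iv) are equivalent. Statement (i) implies (ii), because restriction of $\BT$'s to the generic point is fully faithful (\cite{T}, Thm. 4).

Finally, \cite{GV}, Lem. 8 says, for a regular integral noetherian $Y$ flat over $\mathbb Z$, that (i) holds if all local rings of $Y$ of residue characteristic $p$ and dimension at least $2$ are $p$-quasi-healthy. So (iv) implies (i) by Proposition \ref{P2}.\qed

\subsection{Proofs of the corollaries}

Corollary \ref{C1} is Theorem \ref{T1} (b) for $Z=\{\fm\}$, combined with Fact \ref{F2} and (\ref{EQ1}). Corollary \ref{C3} follows from Theorem \ref{T2} and Lemma \ref{L1}.

In Corollary \ref{C2}, if $Y$ has no critical point, then the extension statements were proved in Subsections \ref{SS61} and \ref{SS62}. If $y$ is a critical point, apply Theorem \ref{T2} to the maximal ideal of $\cO_{Y,y}$. The resulting pair $(\mathcal A,s)$ spreads out to an open neighborhood $Y'$ of $y$ in which the zero locus of $s$ is the closure of $y$. By Lemma \ref{L1}, the quotient of $\mathcal A$ by $\langle s\rangle$ outside this locus shows that $Y'$ is neither $p$-healthy nor healthy.\qed

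\section{Complements to Theorem \ref{T1}}\label{S7}

Let $R$ be regular of dimension $d\ge 2$ and mixed characteristic $(0,p)$. Let $A$, $\fn$, $h$ be attached to $\widehat R$ as in Subsection \ref{SS31}. For $n\ge 0$ we put
$$\fP_n:=\big((x_1^{p^n},\ldots,x_d^{p^n}):h^{(p^n-1)/(p-1)}\big),\qquad\fP:=\bigcap_{n\ge 0}\fP_n.$$
This is the analogue, for the pair $(A,h^{1/(p-1)})$, of the splitting prime of Aberbach and Enescu (\cite{AE}, \cite{S}).

\begin{prop}\label{P3}
If $R$ is excellent, then the equivalent statements of Theorem \ref{T1} (a) hold for $X$ if and only if $\fP$ has height at most $1$.
\end{prop}

\pf We first recall why $\fP$ is the largest proper compatible ideal. Iterating $hJ\subset J^{[p]}$ shows that a proper compatible ideal $J$ lies in each $\fP_n$. Conversely, the flatness of $\sigma$ gives $h\fP_{n+1}\subset\fP_n^{[p]}$, and hence $h\fP\subset(\fP_0\cap\cdots\cap\fP_n)^{[p]}$ for all $n$. By Chevalley's lemma, $h\fP\subset\fP^{[p]}+\fn^i$ for all $i$. So $\fP$ is compatible.

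A critical point of $\Spec(\widehat R)$ gives a compatible prime of height at least $2$ by Lemma \ref{L2} (b), and this prime lies in $\fP$. Conversely, suppose that $\fP$ has height at least $2$, and let $\fQ$ be a minimal prime of it. It is compatible by Lemma \ref{L2} (c). It contains $h$, as otherwise $\fQ A_{\fQ}\subset\fQ^2A_{\fQ}$. By Lemma \ref{L2} (a) and Fact \ref{F2}, it defines a critical point of $\Spec(\widehat R)$.

It remains to show that $X$ has a critical point if and only if $\Spec(\widehat R)$ has one. If $\fp\in X$ is critical, so is each minimal prime of $\fp\widehat R$, because the formal fibers are regular. Conversely, let $\fq$ be a critical prime of $\widehat R$ and let $\fp:=\fq\cap R$. A regular system of parameters $t_1,\ldots,t_c$ of $R_{\fp}$ extends to one, $t_1,\ldots,t_{c'}$, of $\widehat R_{\fq}$. If $c=c'$, then $\fp$ is critical by faithful flatness. If $c<c'$, then $p$ lies in the ideal $(t_1^p,\ldots,t_c^p)$ of the faithfully flat $R_{\fp}$-algebra $\widehat R_{\fq}/(t_{c+1},\ldots,t_{c'})$. So $p\in(t_1^p,\ldots,t_c^p)R_{\fp}$. If $c\ge 2$, then $\fp$ is critical. If $c=1$, then $\fp=(\pi)$ and $\pi^p$ divides $p$ in $R$, so $\fm$ is critical.\qed

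For $p=2$ we have $h\in\fP$. The condition of Proposition \ref{P3} then says that for each $b\in A$ outside the minimal primes of $(h)$, there exists $n$ with $bh^{2^n-1}\notin(x_1^{2^n},\ldots,x_d^{2^n})$. If $k$ is perfect, this is Glassbrenner's criterion (\cite{Gl}) for the strong $F$-regularity of $A/hA=\widehat R/2\widehat R$.

\begin{ex}\label{E1}\rm
Suppose that $p$ is a unit times $y_1^{e_1}\cdots y_d^{e_d}$, for a regular system of parameters $y_1,\ldots,y_d$ of $R$. The $y_i$'s that lie in a prime $\fp$ are part of a regular system of parameters of $R_{\fp}$, so the critical points can be read off from the exponents. The ring $R$ is $p$-quasi-healthy if and only if all $e_i$'s are at most $p-1$ and {\it not all} of them equal $p-1$. The scheme $X$ is $p$-healthy if and only if all $e_i$'s are at most $p-1$ and {\it at most one} of them equals $p-1$. In particular, if $p\ge 3$ and $p=y_1\cdots y_d$, then $X$ is healthy and $p$-healthy for every $d$, whereas $(\natural)$ requires $d\le 2p-3$.
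\end{ex}

\begin{ex}\label{E2}\rm
Let $O$ be a discrete valuation ring of mixed characteristic $(0,p)$ with infinite residue field and absolute ramification index at least $p$. Let $Y:=\mathbb A^1_O$. Each closed point of the special fiber is critical, so by Corollary \ref{C2} some open subscheme of $Y$ is not $p$-healthy.

However, $Y$ itself is $p$-healthy. Let $D$ be a $\BT$ over the complement $W$ of finitely many closed points of the special fiber. Let $D_0$ be its pullback along a section $\Spec(O)\to W$. As the affine line is geometrically simply connected in characteristic $0$, the groups $D$ and $D_0\times_OW$ are isomorphic over $Y[\frac1p]$. By \cite{T}, Thm. 4 they are isomorphic over $W$. So $D_0\times_OY$ extends $D$.
\end{ex}

\end{document}
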